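\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\HH{\mathcal H}
\newcommand\MM{\mathcal M}
\newcommand\SL{\mathrm{SL}}
\newcommand\Qbar{\bar\Q}
\newcommand\hh{\hat h}
\newcommand\ip[1]{\langle #1\rangle}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\mult{mult}

\title{Points of small degree on $X(p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve over a number field of degree $d$, and let $p$ be a prime such that the Galois module $E[p]$ is isomorphic to $\Z/p\Z\times\mu_p$. We prove that $p\ll_\varepsilon d^{1+\varepsilon}$. The exponent $1$ is best possible.
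\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

In 1977 Mazur~\cite{Ma77} listed the primes that occur as orders of rational points on elliptic curves over~$\Q$. Merel~\cite{Me96} proved that over number fields of a given degree~$d$ these primes are again bounded. Oesterl\'e improved the bound to $p\le(1+3^{d/2})^2$; see~\cite{DKSS} for this result, \cite{Pa99} for prime powers, and~\cite{Ya26} for a recent new proof of Merel's theorem.

The largest known examples are much smaller. Let $E$ be the curve $y^2=x^3-x$, and let $p=\pi\bar\pi$ split in $\Z[i]$. Then $E$ has a point of order~$p$ over $\Q(i,E[\pi])$, a field of degree at most $2(p-1)$. Hindry and Silverman~\cite{HS99} showed that $p\ll d\log 2d$ whenever the $j$-invariant is an algebraic integer. It is an old problem to prove a polynomial bound for all curves (see~\cite{CP18}), and the expected exponent is $1+\varepsilon$.

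A rational point of order~$p$ gives an exact sequence of Galois modules
\begin{equation}\label{eseq}
0\to\Z/p\Z\to E[p]\to\mu_p\to0 .
\end{equation}
In the example above the sequence splits. The curves for which it splits are parametrized by the standard model over~$\Q$ of the modular curve $X(p)$. For them we obtain the expected exponent, with no condition on the field or on the $j$-invariant.

\begin{theorem}\label{thmain}
For every $\varepsilon>0$ there is a constant $c(\varepsilon)$ with the following property. Let $K$ be a number field of degree~$d$, let $E$ be an elliptic curve over~$K$, and let $p$ be a prime such that $E[p]\cong\Z/p\Z\times\mu_p$ over~$K$. Then $p\le c(\varepsilon)d^{1+\varepsilon}$.
\end{theorem}

Together with the example and with Maschke's theorem, this gives the following.

\begin{corollary}
\begin{enumerate}
\item Every non-cuspidal point of $X(p)$ has degree at least $p^{1-o(1)}$ over~$\Q$. For $p\equiv1\bmod4$ the least such degree is $p^{1+o(1)}$.
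\item If $E(K)$ has a point of prime order $p>c(\varepsilon)[K:\Q]^{1+\varepsilon}$, then $p$ divides $[K(E[p]):K]$.
\end{enumerate}
\end{corollary}

As far as we know, only exponential bounds have been published, even in the split case. Over~$\Q$, curves with split $p$-torsion are well understood by the work of Bilu, Parent and Rebolledo~\cite{BP11,BPR13}. According to \cite[Section~1.4]{Tu26}, Alp\"oge has announced, so far without proofs, a solution of Serre's uniformity problem which would give $p\ll d^4$. We do not treat the case when~\eqref{eseq} does not split. The splitting is needed for the lower bound in Section~\ref{ssiegel}, and it also supplies the large group of symmetries used in Sections~\ref{scurves} and~\ref{sproof}.

Here is the idea of the proof. Suppose that $x_1,\ldots,x_d$ are the conjugates of a point of $X(p)$ with $d\le p^{1-\varepsilon}$. Using Siegel functions as in~\cite{HS99}, we show that these points have very large height, at least of order $p^3/d$. As in~\cite{Me96,Pa99}, the sum $x_1+\cdots+x_d$ is torsion in the winding quotient of the Jacobian. For these two facts to be compatible, many N\'eron--Tate products $\ip{T_mx_i,x_{i'}}$ have to be abnormally negative.

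We exclude this by the method of Vojta and Bombieri~\cite{Vo91,Bo90}, using an auxiliary modular form in two variables which vanishes along Hecke correspondences. All our points have the same height, so the lemmas of Roth and Dyson are not available. We use instead the automorphisms of $X(p)$, which turn each abnormal pair into about $p^3$ such pairs. This is too many for all the small auxiliary forms to vanish at them.

\subsection{Plan of the article}

Section~\ref{sxp} describes the curve and its correspondences. In Section~\ref{ssiegel} we bound from below the height of a point of small degree. Section~\ref{snt} contains two inequalities for the N\'eron--Tate pairing, and Section~\ref{srel} contains the relation that comes from the winding quotient. In Section~\ref{scurves} we study curves on $X(p)\times X(p)$ and deduce an interpolation theorem. The auxiliary forms are constructed in Section~\ref{saux}, and Theorem~\ref{thmain} is proved in Section~\ref{sproof}.

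\subsection{Notation and conventions}

\paragraph{Constants.}
We fix $\varepsilon\in(0,1)$ and a positive number~$\delta$, small in terms of~$\varepsilon$. The prime~$p$ is always large in terms of both. The constants implied by $O(\cdot)$ and~$\ll$ are absolute. We write $A\lessapprox B$ if $A\le p^{O(\delta)}B$. For example, a positive integer not exceeding $p^{O(1)}$ has $\lessapprox1$ divisors.

\paragraph{Heights.}
We fix an embedding $\Qbar\subset\C$ and put $\zeta=e^{2\pi i/p}$. Absolute values extend the usual ones on~$\Q$, and $n_v$ is the local degree. For data defined over a number field~$L$, the symbol $\sum'_v$ means $[L:\Q]^{-1}\sum_vn_v$. We denote by~$h$ the absolute logarithmic Weil height of a number, or the projective height of a vector.

\section{The curve $X(p)$ and its correspondences}\label{sxp}

Let $Y$ be the fine moduli curve over~$\Q$ of triples $x=(E,P,C)$, where $P$ is a point of order~$p$ on~$E$ and $C$ is a subgroup of order~$p$ not containing~$P$. Let $X$ be its compactification and $J$ the Jacobian of~$X$. We put $h(x)=h(j(x))$ for $x\in Y(\Qbar)$.

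Over $\Qbar$ a triple determines a basis $(P,Q)$ of $E[p]$, where $Q\in C$ and $e_p(P,Q)=\zeta$. In this way $Y(\C)=\Gamma(p)\backslash\HH$. The group $G=\SL_2(\F_p)/\{\pm1\}$ acts on~$X$ by change of basis, and the quotient is the $j$-line. We put
$$
M=|G|=p(p^2-1)/2 .
$$
The Galois group of~$\Q$ acts on~$G$ through conjugation by diagonal matrices. The bundle~$\omega$ of modular forms of weight~$1$ has degree $M/12$, and the canonical bundle has degree less than $M/6$.

Near a cusp $E$ is a Tate curve, and $z=q^{1/p}$ is a local parameter. The point $\zeta$ of the Tate curve has a coordinate vector $\pm\mathbf v$, and the cusps correspond bijectively to the non-zero vectors $\pm\mathbf v\in\F_p^2$.

For $x,y\in Y(\C)$ an isogeny $E_x\to E_y$ has a \textsl{matrix} $\nu\in\mathrm M_2(\F_p)$, defined up to sign, whose determinant is the degree of the isogeny. Between $gx$ and $g'y$ the same isogeny has matrix $g'\nu g^{-1}$. If $E_x$ has no complex multiplication, there is at most one cyclic isogeny $E_x\to E_y$, up to sign.

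\subsection{Hecke operators}

For $a\in\F_p^\times/\{\pm1\}$ put $\ip a(E,P,C)=(E,aP,C)$. For $p\nmid m$ let $T_mx$ be the sum of the quotients of the triple~$x$ by all subgroups of order~$m$, and let $T_m^0x$ be the same sum over the cyclic subgroups. These operators are defined over~$\Q$, they commute, and
\begin{equation}\label{ecyc}
T_m=\sum_{r^2\mid m}\ip rT^0_{m/r^2}.
\end{equation}
They send a fibre of~$j$ to a sum of fibres.

\subsection{Special curves}

The \textsl{degree} of a curve $W\subset X\times X$ is the sum of the degrees of its two projections. A \textsl{fibre} is a curve $\{x\}\times X$ or $X\times\{x\}$.

An irreducible curve is \textsl{special} if it lies over a modular curve $\Phi_n(j,j')=0$. It is then the closure of the image of the graph in $\HH\times\HH$ of a primitive integer matrix of determinant~$n$. At each of its points in $Y\times Y$ there is a cyclic isogeny of degree~$n$ with a fixed matrix $\pm\nu\ne0$. We call $(n,\nu)$ the \textsl{type} of the curve. Each projection has degree $n\prod_{\ell\mid n,\ \ell\ne p}(1+1/\ell)$. The branches through a point of $Y\times Y$ correspond to distinct isogenies, so the curve is smooth at the points without complex multiplication. If $p\nmid n$, then all pairs of type $(n,\nu)$ lie on a single special curve.

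We denote by $W_{a,m}$ the graph of $\ip aT_m^0$. It is the special curve of type
\begin{equation}\label{etype}
\bigl(m,\ a^{-1}\mathrm{diag}(1,a^2m)\bigr).
\end{equation}

\section{Siegel functions and points of small degree}\label{ssiegel}

To prove Theorem~\ref{thmain} it suffices to show that the following situation is impossible for large~$p$. We assume it until the end of the article.
\begin{itemize}
\item $x_1=(E,P,C)$ is a point of~$Y$ whose field of definition $K$ has degree $d\le p^{1-\varepsilon}$;
\item $x_1,\ldots,x_d$ are its conjugates, and $D=x_1+\cdots+x_d$;
\item $H$ is the group of those $a\in\F_p^\times/\{\pm1\}$ for which $\ip aD=D$.
\end{itemize}
The diamond operators act freely on~$Y$, so $|H|\le d$.

\begin{proposition}\label{plarge}
The number $j(E)$ is not an algebraic integer, and $h(x_1)\gg p^3/d$. In particular, $E$ has no complex multiplication.
\end{proposition}

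\subsection{Siegel functions}

We shall work with the curve $E'=E/C$. Let $j'$ be its invariant and $P'$ the image of~$P$. If a place~$v$ of~$K$ is infinite, or if $|j'|_v>1$, then $E'(\bar K_v)=\bar K_v^\times/q^\Z$. Put $t_v=-\log|q|_v$. For finite~$v$ we have $t_v=\log|j'|_v$. For infinite~$v$ we choose $q$ so that $t_v\ge\pi\sqrt3$, and then $t_v=\log^+|j'|_v+O(1)$.

Represent a non-zero point by~$u$ with $|u|_v=|q|_v^b$ and $0\le b<1$. We view $b=b_v(u)$ as a homomorphism to $\R/\Z$. The N\'eron function is minus the logarithm of the absolute value of the Siegel function \cite[Chapter~2]{KL81}:
$$
\lambda_v(u)=\frac{t_v}2B_2(b)+R_v(u),\qquad
R_v(u)=-\log\Bigl|(1-u)\prod_{n\ge1}(1-q^nu)(1-q^n/u)\Bigr|_v .
$$
Here $B_2(b)=b^2-b+1/6$, which is a positive definite function on $\R/\Z$. We have $R_v\ge0$ for finite~$v$. At the remaining places, where $|j'|_v\le1$, the N\'eron function $\lambda_v$ is non-negative. For every non-zero torsion point of $E'(K)$ the sum $\sum_vn_v\lambda_v$ vanishes. See \cite[Chapter~VI]{Si94} for these facts.

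The next lemma is a variant of an inequality of Elkies.

\begin{lemma}\label{lelkies}
If $v$ is infinite and $u_1,\ldots,u_n$ are distinct points with $n\le p$, then
$\sum_{i\ne i'}R_v(u_i/u_{i'})\ge-O(n\log p)$.
\end{lemma}

\begin{proof}
For $\theta\ge0$ put $\phi_\theta(u)=\phi_\theta(1/u)=-\log|1-e^{-\theta}u|$, where $|u|\le1$, and put $R^\theta(u)=\sum_{l\in\Z}\phi_\theta(q^lu)$. Thus $R^0=R_v$. For $\theta>0$ the expansion
$$
\phi_\theta(u)=\sum_{m\ge1}m^{-1}e^{-m\theta}e^{-m|\log|u||}\cos(m\arg u)
$$
shows that $\phi_\theta$ is positive definite, and hence so is $R^\theta$. For $|u|\le1$ we have $\partial\phi_\theta/\partial\theta\le|u|$, which gives $R_v\ge R^\theta-3\theta$. The sum in question is therefore at least $-nR^\theta(1)-3\theta n^2$. Take $\theta=1/p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{plarge}]
Let $S$ consist of the infinite places, and of the finite places with $|j'|_v>1$ and $b_v(P')\ne0$. Outside~$S$ the function $\lambda_v$ is non-negative on the non-zero multiples of~$P'$.

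Fix $w\in S$. There is a set $A$ of at least $p/8$ multiples of~$P'$ whose images under $b_w$ lie in an arc of length $1/8$. On the differences of these images $B_2\ge1/20$. Sum the relation $\sum_vn_v\lambda_v=0$ over the differences of distinct elements of~$A$. Using Lemma~\ref{lelkies}, and the positive definiteness of~$B_2$ at the places other than~$w$, we obtain
$$
0\ge\frac{|A|^2}{40}n_wt_w-\frac{|A|}{12}\sum_{v\in S}n_vt_v-O(d|A|\log p).
$$
Hence
\begin{equation}\label{espike}
p\,n_wt_w\ll\sum_{v\in S}n_vt_v+d\log p\ll d\bigl(h(j')+\log p\bigr).
\end{equation}

If $S$ had only infinite places, we could take $w$ with maximal $t_w$, and the first inequality would give $p\ll d\log p$. This is false, so we may take $w$ finite.

At $w$ the point $P'$ does not lie in the subgroup $\mu_p$ of the Tate curve. Since $E\cong E'/\ip{P'}$, we get $\log|j(E)|_w=t_w/p>0$, and the kernel $C$ of the dual isogeny is the subgroup $\mu_p$ of the Tate curve~$E$. As $P\notin C$, the curve $E''=E/\ip P$ has $\log|j(E'')|_w=t_w/p^2$. But $j(E'')\in K$, so $n_wt_w\ge p^2\log2$. Now~\eqref{espike} gives $h(j')\gg p^3/d$. Finally, $h(j(E))=h(j')+O(\log p)$ by \cite[Theorem~1.1]{Pz19}.
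\end{proof}

\subsection{Two more properties}

\begin{lemma}\label{ltwo}
\begin{enumerate}
\item\label{iord} The curve $E$ is not potentially supersingular at any place above~$p$.
\item\label{ifib} A fibre of~$j$ contains at most $2|H|$ of the points $x_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
If~\ref{iord} failed, $P$ would lie in the formal group over an extension of ramification index at most~$6$. This would force $6d\ge p-1$.

For~\ref{ifib}, consider the projective image of the Galois group of $\Q(j(E))$ in $\mathrm{PGL}(E[p])$. The Galois group of~$K$ maps to a cyclic subgroup of index at most $d<p$. The order $[K(\zeta):K]$ of this subgroup divides $p-1$ and exceeds~$5$. So the whole image has order prime to~$p$, and by Dickson's classification it is cyclic or dihedral. It normalizes the cyclic subgroup, and therefore preserves the unordered pair of lines $\{\ip P,C\}$. The conjugates with a given $j$-invariant and a given ordering of this pair form one $H$-orbit.
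\end{proof}

\section{The N\'eron--Tate pairing}\label{snt}

To a divisor $A$ on $X$ we attach the class of $A-M^{-1}(\deg A)\,j^*(\infty)$ in $J(\Qbar)\otimes\Q$, and we denote by $\ip{A,B}$ the N\'eron--Tate product of two such classes. It is invariant under~$G$ and under the Galois group. The divisor of a modular form has class zero. By the Manin--Drinfeld theorem, so has every cusp.

\begin{proposition}\label{pnt}
\begin{enumerate}
\item\label{imum} For distinct $x,y\in Y(\Qbar)$ we have $\ip{x,y}\le O\bigl((h(x)+h(y)+\log p)/M\bigr)$.
\item\label{ilow} If $y\in Y(\Qbar)$ is not potentially supersingular at any place above~$p$, then $\ip{y,y}\ge h(y)/7-O(1)$.
\end{enumerate}
\end{proposition}

The first part is Mumford's inequality~\cite{Mu65} with a uniform error term. See~\cite{Br14,Pa18} for related estimates. We put $\hh=\ip{x_1,x_1}$. By Propositions~\ref{plarge} and~\ref{pnt} and Lemma~\ref{ltwo},
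\begin{equation}\label{ehh}
\hh\gg h(x_1)\gg p^3/d>p^2 .
\end{equation}

For the proof we introduce at every place~$v$ a symmetric $G$-invariant Green function $g_v(x,y)$.

\subsection{The infinite places}

Let $V=\pi M/3$ be the hyperbolic area of $Y(\C)$, let $K_t$ be its heat kernel, and put
$$
g_v(x,y)=2\pi\int_0^\infty\bigl(K_t(x,y)-1/V\bigr)\,dt .
$$
Let $\iota(x)$ be the imaginary part of the point $\tau$ of the standard fundamental domain with $j(\tau)=j(x)$. Then $\iota(x)\ll1+\log^+|j(x)|$.

An element of $\Gamma(p)$ that moves $\tau$ by a distance less than~$1$ is a translation by a multiple of~$p$. So a disc of radius $1/2$ contains $O(1+\iota(x)/p)$ points of the orbit. The usual bounds for the heat kernel of~$\HH$ then give
$$
K_1(x,x)\ll1+\iota(x)/p,\qquad
\lim_{y\to x}\Bigl(2\pi\int_0^1K_t(x,y)\,dt+\log\mathrm{dist}(x,y)\Bigr)\ll1+\iota(x)/p .
$$
By Selberg's theorem~\cite{Se65} the spectrum of the Laplacian on the orthogonal complement of the constants lies in $[3/16,\infty)$. Hence, for $t\ge1$,
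$$
|K_t(x,y)-1/V|\le e^{-3(t-1)/16}K_1(x,x)^{1/2}K_1(y,y)^{1/2}.
$$
Use this for $t\ge T=20\log(p\,\iota(x)\iota(y))$, and use $K_t\ge0$ for $t\le T$. This gives the first of the inequalities
\begin{equation}\label{earch}
g_v(x,y)\ge-O\Bigl(\frac{\log(p\,\iota(x)\iota(y))}M\Bigr),\qquad
\lim_{x\to y}\bigl(g_v(x,y)+\log\mathrm{dist}(x,y)\bigr)\le O\Bigl(1+\frac{\iota(y)}p\Bigr).
\end{equation}
The second follows by cutting the integral at $t=1$.

The sum over~$G$ is the Green function of $\SL_2(\Z)\backslash\HH$. Thus
\begin{equation}\label{elevelone}
\sum_{g\in G}g_v(gx,y)=-\log\bigl(|j(x)-j(y)|_v\,\|\Delta(x)\|_v\,\|\Delta(y)\|_v\bigr)+c_v,
\end{equation}
where $\|\Delta\|_v=|\Delta(\tau)|(\mathrm{Im}\,\tau)^6$ and $c_v$ is an absolute constant.

\subsection{The finite places}

Let $\Xi$ be the set of points of the Berkovich curve of~$X$ over $\C_v$ that lie above the Gauss point of the $j$-line. Let $g_v$ be the Green function of the uniform measure on~$\Xi$, normalized by $\sum_{\xi\in\Xi}g_v(x,\xi)=0$; see~\cite{Zh93,Th05}. It has the following properties.
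\begin{itemize}
\item For a rational function $U$, the difference $-\log|U(y)|_v-g_v(\dv U,y)$ is constant.
\item The function $g_v(x,\cdot)$ attains its minimum on~$\Xi$.
\item Let $y$ lie in a component of the complement of~$\Xi$ which is an open unit disc, with coordinate~$u$ and boundary point~$\xi$. Then $g_v(x,y)$ equals $g_v(x,\xi)$ for $x$ outside this disc, and $g_v(\xi,\xi)-\log|u(x)-u(y)|_v$ for $x$ inside.
\item Formula~\eqref{elevelone} holds with $\|\Delta\|_v=\max(1,|j|_v)^{-1}$ and $c_v=0$.
\end{itemize}

We use the model of $X$ over $\Z[\zeta]$ described in \cite[Chapters~10 and~13]{KM85}. It is smooth outside the supersingular points in characteristic~$p$, and $z$ is a parameter along each cusp. If $v\nmid p$, then $\Xi$ is a single point and $g_v\ge0$.

If $v\mid p$, the special fibre has $p+1$ components. So $\Xi$ consists of points $\xi_L$ indexed by the lines $L\subset\F_p^2$, and the cusp $\pm\mathbf v$ lies in a disc attached to the $\xi_L$ with $\mathbf v\in L$. Let $U_L$ be the conjugate of the modular unit $p^{12}\Delta(p\tau)/\Delta(\tau)$ which has order $p(p-1)$ at the $(p-1)/2$ cusps with $\mathbf v\in L$ and order $1-p$ at the other cusps. For $|j(y)|_v\le1$ the properties above give
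$$
-\log|U_L(y)|_v=\tfrac12(p-1)^2(p+1)\,g_v(\xi_L,y)+\mathrm{const}.
$$
Both $U_L$ and $p^{12}/U_L$ are integral over $\Z[j]$, by \cite[Chapter~12]{La87}. So the left side lies between $0$ and $12\log p$. The function $g_v(\xi_L,\cdot)$ is constant on the closure of each disc where $|j|_v>1$, and it has mean zero on~$\Xi$. Therefore
\begin{equation}\label{ep}
|g_v(\xi_L,y)|\ll\frac{\log p}M,\qquad g_v(x,y)\ge-O\Bigl(\frac{\log p}M\Bigr)
\end{equation}
for all $x$ and $y$.

\subsection{Proof of Proposition~\ref{pnt}}

For divisors $A,B$ of degree zero on~$Y$ with disjoint supports, $g_v(A,B)$ is N\'eron's local symbol, and $\ip{A,B}=-\sum'_vg_v(A,B)$; see~\cite{Gr86}. Put
$$
h^*(x)=-{\sum_v}'\log\|\Delta(x)\|_v=h(x)+O\bigl(\log(2+h(x))\bigr).
$$
Take $A=x-M^{-1}j^*(a)$ and $B=y-M^{-1}j^*(b)$ with general $a,b\in\Qbar$. By~\eqref{elevelone} and the product formula,
\begin{equation}\label{eformula}
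\ip{x,y}=-{\sum_v}'g_v(x,y)+\frac{h^*(x)+h^*(y)+O(1)}M .
\end{equation}
Part~\ref{imum} now follows from~\eqref{earch} and~\eqref{ep}.

Formula~\eqref{eformula} remains true for $x=y$ if we read $g_v(y,y)$ as $\lim_{x\to y}(g_v(x,y)+\log|t(x)|_v)$, where $t\in\Qbar(X)$ is a local parameter at~$y$; see \cite[Section~5]{Gr86}. Measure differentials by the hyperbolic metric at the infinite places, and by the smooth part of the model at the finite places. By~\eqref{earch} and~\eqref{ep},
$$
\ip{y,y}\ge-{\sum_v}'\log\|dt(y)\|_v-O\bigl(1+h(y)/p\bigr).
$$
By the product formula we may replace $(dt)^6$ here by $\Theta=\Delta\cdot(dq/q)^6$, which has no zeros or poles on~$Y$. At every cusp $\Theta=p^6z^{p-6}(1+\cdots)(dz)^6$, and every component of every fibre of the model meets a cusp. Hence $\|\Theta(y)\|_v=|p|_v^6\|\Delta(y)\|_v^{1-6/p}$ for finite~$v$. For infinite~$v$ the norm $\|\Theta\|_v$ is a constant multiple of $\|\Delta\|_v$. It follows that $\ip{y,y}\ge h^*(y)/6-O(1+h(y)/p)$, which proves part~\ref{ilow}. \qed

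\section{The principal relation}\label{srel}

Put
$$
\mathbf T=\sum_{m\le p^{2+2\delta},\ p\nmid m}\frac{e^{-m/p^{2+\delta}}}m\,T_m .
$$

\begin{proposition}\label{prel}
We have $|\ip{\mathbf TD,D}|\le\frac12\ip{D,D}$.
\end{proposition}

\begin{proof}
The map $(E_1,P_1)\mapsto(E_1/\ip{pP_1},P_1,E_1[p]/\ip{pP_1})$ identifies $X$ over~$\Q$ with the quotient of $X_1(p^2)$ by the diamond operators congruent to~$1$ modulo~$p$. So $J$ is isogenous over~$\Q$ to a product of abelian varieties $A_f$. Here $f=\sum a_mq^m$ is a newform of weight~$2$ and level $N_f\in\{p,p^2\}$, with character of conductor dividing~$p$. In particular $a_p=0$ when $N_f=p^2$.

The operators $T_m$ are normal and commute, so $J(\Q)\otimes\C$ is an orthogonal sum of eigenspaces with eigenvalues $(a_m)$. By Kato's theorem \cite[Corollary~14.3]{Ka04}, the group $A_f(\Q)$ is finite if $L(f,1)\ne0$. Hence only forms with $L(f,1)=0$ occur.

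Put $S_f(u)=\sum_ma_me^{-m/u}/m$. The functional equation gives
$$
L(f,1)=S_f(u)+\eta\,S_{\bar f}\bigl(N_f/(4\pi^2u)\bigr),\qquad|\eta|=1 .
$$
So for our forms $S_f(u)\ll e^{-p^\delta}$ when $u\ge N_fp^\delta$. The eigenvalue of $\mathbf T$ is
$$
S_f(p^{2+\delta})-\frac{a_p}pS_f(p^{1+\delta})+O\bigl(p^3e^{-p^\delta}\bigr),
$$
and this is less than $1/2$ in absolute value for both values of~$N_f$. It remains to note that the class of~$D$ lies in $J(\Q)\otimes\Q$.
\end{proof}

\section{Curves on $X\times X$}\label{scurves}

\subsection{Small and large curves}

For a divisor $W$ whose projections have degrees $d_1,d_2$, put $\|W\|^2=2d_1d_2-W^2$. By the Hodge index theorem this quadratic form is positive semi-definite. Suppose that $W$ is a reduced curve containing no fibre. All its components have positive genus, so the adjunction formula gives
\begin{equation}\label{eadj}
\|W\|^2+\sum_u\mult_uW\,(\mult_uW-1)\le\tfrac12(\deg W)^2+\tfrac16M\deg W .
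\end{equation}
This is useful when $\deg W\gg M$. The other curves can be described completely. The idea of recognizing special curves by their behaviour under Hecke operators goes back to Edixhoven~\cite{Ed98}.

\begin{lemma}\label{lsmall}
Let $W$ be a reduced curve defined over~$\Q$, containing no fibre, with $\deg W\le M/1000$. Then all geometric components of~$W$ are special.
\end{lemma}

\begin{proof}
The operators $T_2$ and $\ip2$ lie in the centre of the ring of $\Q$-endomorphisms of~$J$. Indeed, non-conjugate newforms give non-isogenous varieties $A_f$, and the algebra of $\Q$-endomorphisms of $A_f$ is the coefficient field of~$f$; see~\cite{Ri80}.

View $W$ as a correspondence, and put $A(x)=WT_2x-T_2Wx$. Then $A(x)-A(x')$ is the divisor of a function of degree at most $6\deg W$. By Abramovich's theorem~\cite{Ab96}, a non-constant function on~$X$ has degree at least $7M/800$. So $A(x)$ does not depend on~$x$. For general~$x$ its support avoids any given finite set, and hence $A(x)=0$. The same argument applies to~$\ip2$. Thus $W$ commutes on divisors with every $T^0_{2^l}$, this operator being a polynomial in $T_2$ and~$\ip2$.

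Let $x$ have complex multiplication by a maximal order in which $2$ splits, and suppose that $Wx$ contains no cusp. There are infinitely many such~$x$. Some power of a prime above~$2$ has a generator congruent to~$1$ modulo~$p$. So $x$ occurs in $T^0_{2^l}x$ for infinitely many~$l$, and for these~$l$ every point $y$ of $Wx$ occurs in $T^0_{2^l}Wx$. Therefore $y$ receives cyclic isogenies of two different degrees from the same point of $Wx$, and it has complex multiplication.

By Andr\'e's theorem~\cite{An98}, an irreducible plane curve containing infinitely many pairs of singular moduli is a horizontal line, a vertical line, or a curve $\Phi_n=0$. This proves the lemma.
\end{proof}

\subsection{Packets}

Let $N$ be an integer with $1\le N\le p^{2+2\delta}$. A \textsl{packet} is a non-empty sum $Z$ of distinct curves $W_{a,m}$ with $N\le m<2N$, all having the same value of $a^2m\bmod p$. This value is the \textsl{class} of the packet, and we put $\lambda=\mathrm{diag}(1,a^2m)$. By~\eqref{etype}, the packet is stable under the group
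$$
G_\lambda=\{(g,\lambda g\lambda^{-1}):g\in G\},
$$
which is normalized by the Galois group. Let $r(m)^2$ be the largest square dividing~$m$. The \textsl{weight} of~$Z$ is
$$
w(Z)=\frac Np\cdot\#\{\text{values of $a$ occurring in $Z$}\}+\sum_{W_{a,m}\subset Z}r(m).
$$

\begin{proposition}\label{pinter}
There is an absolute constant $c_1$ such that $Z\cdot W\le p^{2+c_1\delta}w(Z)\deg W$ for every packet~$Z$ and every irreducible curve~$W$.
\end{proposition}

\begin{proof}
Write $w=w(Z)$. The packet has at most $w$ components, and $N\le pw$. Hence
$$
\deg Z\lessapprox Nw\lessapprox p^2w,\qquad M\deg Z\lessapprox p^4w^2 .
$$
This settles the case of a fibre, and by~\eqref{eadj} it also gives $\|Z\|\lessapprox p^2w$.

Suppose that $W$ is not a fibre, and let $W'$ be the union of its Galois conjugates. If $\deg W'>M/1000$, then $\|W'\|\ll\deg W'$ by~\eqref{eadj}, and
$$
Z\cdot W'\le\deg Z\deg W'+\|Z\|\,\|W'\|\lessapprox p^2w\deg W' .
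$$
Since $Z$ is defined over~$\Q$, the assertion for~$W$ follows.

By Lemma~\ref{lsmall} it remains to consider a special curve $W$ of type $(n,\nu)$ with $n\le M$. If $W$ is a component of~$Z$, this component contributes $W^2\le(\deg W)^2\lessapprox p^2\deg W$, and we leave it out from now on. Fix a value of~$a$, and let $\MM$ be the set of the corresponding~$m$. They lie in one residue class modulo~$p$. It suffices to prove that
\begin{equation}\label{egoal}
\sum_{m\in\MM}W_{a,m}\cdot W\lessapprox p^2n\Bigl(\frac Np+\sum_{m\in\MM}r(m)\Bigr).
\end{equation}
Put $\rho=a\lambda^{-1}\nu$. This matrix is not zero. If it is scalar, then $p\nmid n$.

\medskip\noindent\textit{Intersections in $Y\times Y$.}
Distinct graphs in $\HH\times\HH$ meet transversally. So we have to count the points $(x,y)$ together with non-proportional cyclic isogenies $\varphi,\psi:E_x\to E_y$ of the two given types. The endomorphism $\alpha=\varphi^\vee\psi$ is not in~$\Z$. It has degree $mn$ and matrix $\pm m\rho$. The data are determined up to signs by $x$, by $\alpha$, and by the subgroup $\ker\psi$ of $\ker\alpha$.

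Let $t$ be the trace of~$\alpha$, so that $t^2<4mn$, and let $u$ be the largest integer dividing~$\alpha$. Then $\ker\alpha$ has $\lessapprox u$ subgroups. By the standard upper bound for class numbers, there are $\lessapprox\sqrt{mn}/u$ pairs $(E_x,\alpha)$ with given $m,t,u$. Since $u\mid mn$, there are $\lessapprox\sqrt{mn}$ triples $(E_x,\alpha,\ker\psi)$ with given $m$ and~$t$.

Suppose that $\rho$ is not scalar. Its centralizer in $\SL_2(\F_p)$ has $O(p)$ elements, so a triple comes from $O(p)$ points~$x$. The trace is determined modulo~$p$ up to sign, so it takes $O(1+\sqrt{mn}/p)$ values. Each $m$ therefore contributes $\lessapprox p\sqrt{mn}+mn\lessapprox p^2n$.

Suppose that $\rho$ is scalar. Then $\alpha\in\Z+p\,\mathrm{End}(E_x)$. Hence $p^2$ divides $4mn-t^2$, and the number of triples for given $m,t$ is only $\lessapprox\sqrt{mn}/p$. In particular $Nn\gg p^2$. The class of $\pm t$ modulo~$p$ is the same for all $m\in\MM$, so $t$ takes $O(\sqrt{Nn}/p)$ values in all. Each of them determines $m$ modulo~$p^2$, which leaves $\lessapprox1$ values of~$m$. A triple comes from at most $M$ points~$x$. The total for all~$m$ is $\lessapprox MNn/p^2\le pNn$.

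\medskip\noindent\textit{Intersections at the cusps.}
Over a given cusp $\pm\mathbf v$ of the first factor, the curve $W_{a,m}$ has Puiseux branches $z'=\eta z^{m_1/m_2}$. Here $m=m_1m_2$, the number $\eta$ is a root of unity, and the isogeny acts on the multiplicative group as the $m_1$th power. There are at most $m_2$ branches for each factorization. The same holds for $W$, with $n=n_1n_2$. So a pair of factorizations contributes at most
$$
m_2n_2\min(m_1/m_2,\,n_1/n_2)=\min(m_1n_2,\,m_2n_1)\le\sqrt{mn}.
$$
It contributes nothing unless two such branches lead to the same cusp of the second factor, and this forces $\rho\mathbf v=\pm(n_1/m_1)\mathbf v$.

If $\rho$ is not scalar, fewer than $p$ cusps are eigenvectors. Each $m$ then contributes $\lessapprox p\sqrt{mn}\lessapprox p^2n$.

Let $\rho$ be scalar. There are fewer than $p^2$ cusps and $\lessapprox1$ factorizations $n=n_1n_2$; fix one of each. We have $n\equiv\rho^2m$, so $(n_1,n_2)\equiv\pm\rho\,(m_1,m_2)\bmod p$. Thus $m_1,m_2$ are determined modulo~$p$ up to sign, and $m_1n_2\equiv m_2n_1$.

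The equality $m_1n_2=m_2n_1$ holds for at most one factorization of each~$m$. In that case $m_1n_2\le n\gcd(m_1,m_2)\le n\,r(m)$.

If the two numbers differ, the larger one exceeds~$p$, and so the smaller one is at most $2Nn/p$. By symmetry we may assume that $m_1\le m_2$. Then $m_1\le\sqrt{2N}$ takes $\lessapprox1$ values. For each of them $m_2$ takes $O(1+N/(pm_1))$ values, each contributing at most $\min(m_1n,2Nn/p)$. The sum of these contributions is $\lessapprox Nn/p$. This proves~\eqref{egoal}.
\end{proof}

\subsection{Interpolation}

Fix a packet~$Z$. We call a pair $(x_i,x_{i'})$ \textsl{aligned} with~$Z$ if there is a cyclic isogeny from $x_i$ to $x_{i'}$ whose matrix is a multiple of~$\lambda$. Such a pair lies on exactly one special curve, and this curve is $G_\lambda$-stable.

By Proposition~\ref{plarge}, the $G_\lambda$-orbit of a pair $(x_i,x_{i'})$ has exactly $M$ elements. A set $\Omega$ of such orbits is \textsl{sparse} if no special curve~$W$ contains more than $\deg W$ orbits of aligned pairs from~$\Omega$. Let $\Sigma$ be the union of the orbits in~$\Omega$.

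\begin{lemma}\label{lpoints}
If $\Omega$ is sparse, then $\sum_{u\in\Sigma}\mult_uW\le M\deg W$ for every irreducible curve~$W$.
\end{lemma}

\begin{proof}
A fibre meets each orbit at most once, and $d^2\le M$. So assume that $W$ is not a fibre, and let $W'$ be the union of its conjugates.

Suppose that $\deg W'>M/1000$. Let $\Sigma'$ be the union of the orbits of all $d^2$ pairs. By~\eqref{eadj} and the Cauchy--Schwarz inequality,
$$
\sum_{u\in\Sigma'}\mult_uW'\ll Md^2+d\sqrt M\deg W'=o(M\deg W').
$$
The set $\Sigma'$ is Galois-stable, so the assertion for~$W$ follows.

Otherwise $W$ is special, of some type $(n,\nu)$, and it is smooth at the points of~$\Sigma$. The group $G_\lambda$ acts on $\lambda^{-1}\nu$ by conjugation. If this matrix is not scalar, $W$ meets each orbit in $O(p)$ points, and $pd^2=o(M)$. If it is scalar, $W$ meets only orbits of aligned pairs, and we use the sparseness.
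\end{proof}

From now on $k=12p^{10}$ and $\mathcal L=\omega^k\boxtimes\omega^k$.

\begin{proposition}\label{pjets}
Let $\Omega$ be sparse, and let $c,s$ be positive integers such that
\begin{equation}\label{ecs}
c\le\frac{kp^{1-c_1\delta}}{300\,w(Z)},\qquad s\le\frac k{100}.
\end{equation}
Then the jets of order less than~$s$ of a section of $\mathcal L(-cZ)$ can be prescribed arbitrarily at the points of~$\Sigma$.
\end{proposition}

\begin{proof}
Let $\pi$ be the blow-up of $\Sigma$, with exceptional divisor $\mathcal E$, and put
$$
B=\pi^*(\mathcal L-cZ-K_{X\times X})-(s+1)\mathcal E .
$$
By Proposition~\ref{pinter} and Lemma~\ref{lpoints}, the product of $B$ with the strict transform of an irreducible curve~$W$ is at least
$$
\Bigl(\frac{k-2}{12}-\frac k{100}-s-1\Bigr)M\deg W\ge\deg W .
$$
Also $B$ is positive on the exceptional curves. So $B$ is the sum of a nef class and the pull-back of the ample class formed by one fibre of each kind. Thus $B$ is nef and big. By the Kawamata--Viehweg vanishing theorem, $H^1(\pi^*(\mathcal L-cZ)-s\mathcal E)=0$, which implies the assertion.
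\end{proof}

\section{Auxiliary modular forms}\label{saux}

\subsection{A small basis}

We say that a modular form $\phi$ on $\Gamma(p)$ is \textsl{$\kappa$-bounded} if, for every $\gamma\in\SL_2(\Z)$, the expansion $\phi|\gamma=\sum a_nz^n$ has $a_n\in\Z[\zeta]$, with all conjugates of $a_n$ at most $(p(n+1))^\kappa$ in absolute value. The product of a $\kappa$-bounded form and a $\kappa'$-bounded form is $(\kappa+\kappa'+1)$-bounded.

Following Zywina~\cite{Zy24}, we build forms from the Eisenstein series of weight~$1$,
$$
\mathbf e_{a,b}=e_0+\sum_{\substack{m,n\ge1\\m\equiv a}}\zeta^{bn}z^{mn}-\sum_{\substack{m,n\ge1\\m\equiv-a}}\zeta^{-bn}z^{mn}\qquad\bigl((a,b)\in\F_p^2\smallsetminus\{0\}\bigr).
$$
Here $e_0=1/2-\{a/p\}$ if $a\ne0$, and $e_0=(1+\zeta^b)/(2-2\zeta^b)$ if $a=0$. These series are permuted by $\SL_2(\Z)$, so the forms $2p\,\mathbf e_{a,b}$ are $2$-bounded. By a theorem of Khuri-Makdisi~\cite{Kh12}, the algebra they generate contains all modular forms of weight at least~$2$ on $\Gamma(p)$. So there is a basis $(f_i)$ of the forms of weight~$k$ which consists of $3k$-bounded forms. It has $O(kM)$ elements.

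A section of $\mathcal L$ can be written as $F=\sum u_{ii'}f_i(\tau)f_{i'}(\tau')$. We denote by $h(F)$ the projective height of $(u_{ii'})$.

\begin{proposition}\label{psiegel}
Let $Z$ be a packet and $M\le c\le kp$. The space of sections of $\mathcal L$ that vanish to order at least~$c$ along~$Z$ has a basis such that
$$
\sum_Fh(F)\ll c(k+c)^2M\deg Z\,\log p .
$$
\end{proposition}

\begin{proof}
A component $W_{a,m}$ is parametrized by $\tau\mapsto(\gamma\tau,\gamma'(m\tau))$ with some $\gamma,\gamma'\in\SL_2(\Z)$. The vanishing along it means that the series
$$
\Psi_l(\tau)=\sum u_{ii'}\,(f_i|\gamma)(\tau)\cdot\Bigl(\bigl(z\tfrac d{dz}\bigr)^l(f_{i'}|\gamma')\Bigr)(m\tau)\qquad(0\le l<c)
$$
are zero. If $\Psi_0,\ldots,\Psi_{l-1}$ vanish, then $\Psi_l$ is a holomorphic modular form of weight $2k+2l$ on $\Gamma(p)\cap\Gamma_0(m)$. It therefore vanishes as soon as its first $O((k+c)M\deg W_{a,m})$ coefficients do.

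Thus our space is defined by $O(c(k+c)M\deg Z)$ linear equations. Their coefficients lie in $\Z[\zeta]$, and all their conjugates are at most $p^{O(k+c)}$ in absolute value.

By the Bombieri--Vaaler form of Siegel's lemma \cite[Theorem~2.9.4]{BG06}, a space of solutions over a number field has a basis whose heights add up to at most the sum of the (Euclidean) heights of the equations, plus half its dimension times the logarithm of the root discriminant. The last term is $O(k^2M^2\log p)$, which is admissible since $c\ge M$.
\end{proof}

\subsection{A height inequality}

\begin{proposition}\label{pvojta}
Let $Z$ be a packet, and let $s\le\min(k,c)/100$ be a positive integer. Let $F$ be a section of $\mathcal L$ over~$\Qbar$ vanishing to order at least~$c$ along~$Z$. Let $(x,y)$ lie in the $G_\lambda$-orbit of a pair $(x_i,x_{i'})$, and assume that $\dv F-cZ$ has multiplicity less than~$s$ at $(x,y)$. Then
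$$
-c\,\ip{Zx,y}\le c_2\bigl(h(F)+k\hh\bigr)
$$
with an absolute constant~$c_2$.
\end{proposition}

\begin{proof}
On forms of weight~$l$ put $\vartheta=12z\frac d{dz}-plE_2$. This multiple of Serre's derivative raises the weight by~$2$ and commutes with $\SL_2(\Z)$. For $l\le3k$ it takes $\kappa$-bounded forms to $(\kappa+O(1))$-bounded forms. So the forms $\vartheta^nf_i$ with $n<s$ are $O(k)$-bounded.

Since $x$ has no complex multiplication, the divisor $Zx$ is reduced. Let $e\in\{0,1\}$ be its multiplicity at~$y$. The lowest homogeneous part of the Taylor series of~$F$ at $(x,y)$ has degree less than $ce+s$. The curve $Z$ is transversal to $\{x\}\times X$, so this part contains a monomial of degree less than~$s$ in the first variable. Hence, for some $n<s$, the modular form
$$
f=\sum_{i'}b_{i'}f_{i'},\qquad b_{i'}=\sum_iu_{ii'}\,(\vartheta^nf_i)(x),
$$
has order less than $ce+s$ at~$y$. At each point of $Zx$ it has order at least $c-s$. Thus
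\begin{equation}\label{ediv}
\dv f=(c-s)Zx+s'y+R,\qquad0\le s'\le2s,
\end{equation}
where $R$ is effective, does not contain~$y$, and has degree at most $kM/12$.

We bound the height of $\mathbf b=(b_{i'})$. Let $\phi$ be an $O(k)$-bounded form of weight $l\le3k$. All conjugates of all its expansions are at most $p^{O(k)}$ in absolute value on the standard fundamental domain. The $r$th elementary symmetric function of the functions $(\phi|g)^{12}/\Delta^l$, $g\in G$, lies in $\Z[\zeta][j]$ and has degree at most $rl$. It follows that
$$
\bigl|(\phi^{12}/\Delta^l)(x)\bigr|_v\le C_v\max(1,|j(x)|_v)^l,
$$
where $C_v=1$ for finite~$v$ and $C_v=p^{O(k)}$ for infinite~$v$. After rescaling, $\mathbf b$ is algebraic, and by~\eqref{ehh}
$$
h(\mathbf b)\le h(F)+O\bigl(k(h(x)+\log p)\bigr)\le h(F)+O(k\hh).
$$

The norm of $f/\Delta^{k/12}$ to the $j$-line is a polynomial in~$j$. Its roots, with multiplicities, are the $j$-invariants of the zeros of~$f$ in~$Y$. At a finite place its coefficients are at most $|\mathbf b|_v^M$. At an infinite place it is bounded by $(p^{O(k)}|\mathbf b|_v)^M$ on the circle $|j|=1$, and hence so is its Mahler measure. So the heights of the zeros of~$f$ in~$Y$ add up to $O(M(h(\mathbf b)+k\log p))$.

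The cusps have class zero. Therefore Proposition~\ref{pnt}:\ref{imum} gives $\ip{R,y}\le O(h(F)+k\hh)$. Since $\ip{\dv f,y}=0$ and $\ip{y,y}=\hh$, the result follows from~\eqref{ediv}.
\end{proof}

\section{Proof of Theorem~\ref{thmain}}\label{sproof}

For a packet $Z$ put
$$
I_Z(x,y)=\max\bigl(0,-\ip{Zx,y}\bigr),\qquad I(Z)=\sum_{i,i'}I_Z(x_i,x_{i'}).
$$
The function $I_Z$ is constant on $G_\lambda$-orbits. Let $n(Z)$ be the number of pairs aligned with~$Z$, and put $w_0=p^{1+3\delta}$.

\subsection{One packet}

\begin{lemma}\label{lcount}
Let $w(Z)\le2w_0$, and let $\beta\ge\beta_0:=p^{(c_1+1)\delta-1}w(Z)\hh$. If $\Omega$ is a sparse set of orbits on which $I_Z\ge\beta$, then
$$
|\Omega|\lessapprox\deg Z\,\Bigl(\frac{\hh^2}{\beta^3}+\frac1\beta\Bigr).
$$
\end{lemma}

\begin{proof}
We may assume that $\Omega$ is not empty. Put
$$
c=\bigl\lceil k\max\bigl(2c_2\hh/\beta,\ p^{-(c_1+4)\delta}\bigr)\bigr\rceil,\qquad s=\lfloor\min(k,c)/100\rfloor .
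$$
The hypotheses on $\beta$ and $w(Z)$ imply~\eqref{ecs}, and $M\le c\le kp$.

The space of jets of order less than~$s$ at~$\Sigma$ has dimension at least $M|\Omega|s^2/2$. By Proposition~\ref{pjets}, at least this many members of the basis from Proposition~\ref{psiegel}, viewed as sections of $\mathcal L(-cZ)$, have a non-zero jet. Heights are non-negative, so one of these members satisfies
$$
h(F)\ll\frac{c(k+c)^2\deg Z\,\log p}{|\Omega|s^2}.
$$
Apply Proposition~\ref{pvojta} at a point where its jet is not zero. Since $c\beta\ge2c_2k\hh$, we get $c\beta\ll h(F)$. Hence
$$
|\Omega|\lessapprox\frac{\deg Z}\beta\Bigl(\frac{k+c}s\Bigr)^2 .
$$
Finally, $(k+c)/s\ll c/k+k/c\lessapprox\hh/\beta+1$.
\end{proof}

\begin{proposition}\label{ppacket}
If $w(Z)\le2w_0$, then
\begin{equation}\label{epacket}
I(Z)\lessapprox\frac{d^2\hh\,w(Z)}p+\bigl(d^4|H|\hh^2\deg Z\bigr)^{1/3}+\bigl(n(Z)^2d\,\hh^2\deg Z\bigr)^{1/3}+d\deg Z .
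\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{ltwo}:\ref{ifib}, an orbit contains at most $2|H|$ of the pairs $(x_i,x_{i'})$. So any $u$ non-aligned pairs give a sparse set of at least $u/(2|H|)$ orbits.

Any $u$ aligned pairs give a sparse set of at least $u/(2d)$ orbits. Indeed, suppose that $u_W$ of them lie on the special curve~$W$. They belong to at least $u_W/(2d)$ orbits. As $u_W\le d\deg W$, we may keep $\lceil u_W/(2d)\rceil$ of these.

Now consider either the non-aligned pairs, with $n=d^2$, or the aligned pairs, with $n=n(Z)>0$. Let $u(\beta)$ be the number of those with $I_Z\ge\beta$. By Lemma~\ref{lcount},
$$
u(\beta)\le A\bigl(\hh^2\beta^{-3}+\beta^{-1}\bigr)\qquad(\beta\ge\beta_0),
$$
where $1\le A\lessapprox|H|\deg Z$ in the first case and $1\le A\lessapprox d\deg Z$ in the second. Since $u(\beta)$ is an integer, we have $u(\beta)\le2A\hh^2\beta^{-3}$ when moreover $\beta>2A$. Use the trivial bound $u(\beta)\le n$ for $\beta\le\beta_0+(A\hh^2/n)^{1/3}$. As $\beta_0\ge1$, we obtain
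$$
\int_0^\infty u(\beta)\,d\beta\ll n\beta_0+(n^2A\hh^2)^{1/3}+A\log2A .
$$
Adding the two cases gives~\eqref{epacket}.
\end{proof}

\subsection{Summation over packets}

\begin{proposition}\label{psum}
Let $1\le N\le p^{2+2\delta}$ be an integer, let $a\in\F_p^\times$, and let $\MM$ be a set of integers in $[N,2N)$ prime to~$p$. Then
$$
-\sum_{m\in\MM}\ip{\ip aT_m^0D,D}\lessapprox N\,d\hh\,(d/p)^{2/3}.
$$
\end{proposition}

\begin{proof}
The divisor $D$ is $H$-invariant. So $|H|$ times the left side is at most $\sum_ZI(Z)$, for any partition into packets of the family of curves $W_{ab,m}$ with $b\in H$ and $m\in\MM$.

First sort these curves by class. We have $\sum_{m<2N}r(m)\ll N\log2N$, so the weights of the classes add up to $\lessapprox|H|N$. A single class has weight at most
$$
|H|\Bigl(\frac Np+\Bigl(\frac Np+1\Bigr)\sqrt{2N}\Bigr)\ll|H|\sqrt N\,w_0 .
$$

Next list the curves of each class so that equal values of $b$ are consecutive, and cut the list each time the current piece reaches weight~$w_0$. One curve adds at most $w_0/2$ to the weight, so all pieces have weight at most $2w_0$. One cut increases the total weight by at most $N/p\le w_0/2$. Hence a class of weight~$w$ gives at most $1+2w/w_0$ packets, of total weight at most $2w$. In particular it gives $O(|H|\sqrt N)$ packets.

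A pair is aligned with the packets of at most one class. We therefore have
$$
\sum_Zw(Z)\lessapprox|H|N,\qquad\sum_Z\deg Z\lessapprox|H|N^2,\qquad\sum_Zn(Z)\ll d^2|H|\sqrt N .
$$
The number $\varrho$ of packets satisfies $\varrho\le|H|N$ and $\varrho\lessapprox p+|H|N/p$. As $|H|N\lessapprox p^3$, these imply $\varrho^2\lessapprox p|H|N$.

Sum~\eqref{epacket} over the packets, applying H\"older's inequality to the second and third terms. We obtain
$$
\sum_ZI(Z)\lessapprox|H|N\,d\hh\,\biggl(\frac dp+\Bigl(\frac{dp}\hh\Bigr)^{1/3}+\Bigl(\frac{d^2}\hh\Bigr)^{1/3}+\frac N\hh\biggr).
$$
By~\eqref{ehh}, each of the four terms in brackets is $\lessapprox(d/p)^{2/3}$.
\end{proof}

\subsection{Conclusion}

Recall that $d/p\le p^{-\varepsilon}$. We choose $\delta$ so small that the quantities $\lessapprox(d/p)^{2/3}$ appearing below are at most $p^{-\varepsilon/2}$.

The diagonal $W_{1,1}$ is a packet with $N=1$, of degree~$2$ and weight at most~$2$. By Proposition~\ref{ppacket} and~\eqref{ehh}, we have $I(W_{1,1})\lessapprox d\hh\cdot d/p$. The $d$ terms $\ip{x_i,x_i}$ are equal to~$\hh$, and so
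\begin{equation}\label{esignal}
\ip{D,D}\ge d\hh-I(W_{1,1})\ge d\hh/2 .
\end{equation}

By~\eqref{ecyc},
$$
\ip{\mathbf TD,D}=\sum_{r^2m\le p^{2+2\delta},\ p\nmid rm}\frac{e^{-r^2m/p^{2+\delta}}}{r^2m}\,\ip{\ip rT_m^0D,D}.
$$
The term $r=m=1$ is at least $\frac34\ip{D,D}$. Split the other terms into blocks with fixed~$r$ and $N\le m<2N$, where $N$ is a power of~$2$. In each block the coefficients decrease with~$m$ and are at most $1/(r^2N)$. By partial summation and Proposition~\ref{psum}, a block contributes at least $-r^{-2}p^{-\varepsilon/2}d\hh$. Hence
$$
\ip{\mathbf TD,D}\ge\tfrac34\ip{D,D}-O\bigl(p^{-\varepsilon/2}d\hh\log p\bigr).
$$
In view of~\eqref{esignal}, this contradicts Proposition~\ref{prel} when $p$ is large.

Thus, for $p$ large in terms of~$\varepsilon$, the curve $Y$ has no point of degree at most $p^{1-\varepsilon}$. Since $\varepsilon$ is arbitrary, Theorem~\ref{thmain} follows. \qed

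\end{document}
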